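\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,url}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{Theoremx}{Theorem}
\newtheorem*{Corollaryx}{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem*{Conjecturex}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Aff}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\disc}{disc}

\title{Entire Curves on $p$-adic K3 Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J28, 14G22, 32P05, 37P20}

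\begin{document}

\begin{abstract}
For every prime $p$, we construct Zariski dense entire curves on all K3
surfaces over $\CC_p$ that have a genus one fibration, and hence on all
Enriques surfaces. The curves arise from infinite compositions of rational
self-maps near the node of a singular fiber.
\end{abstract}

\maketitle

\section*{Introduction}

An \emph{entire curve} in a variety over a complete and algebraically closed
non-archimedean field is a non-constant analytic map from the affine line.
Since there is no global exponential function, such maps are much scarcer than
over $\CC$. By Berkovich \cite{Be}, a projective curve admits one only if it
is rational, and by Cherry \cite{Ch2}, an Abelian variety admits none. Thus,
an irregular surface has no Zariski dense entire curve, whereas a rational
surface has many. These results say nothing about K3 surfaces. For them, the
obvious entire curves are those that factor through a rational curve, and
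Cherry \cite{Ch1,Ch3} proposed that there are no others.

\begin{Conjecturex}[Cherry]
A non-archimedean entire curve in a projective K3 surface of characteristic
zero is contained in a rational curve.
\end{Conjecturex}

Degeneracy theorems of this kind have been proved for complements of divisors
\cite{ACW} and for certain varieties dominating an elliptic curve \cite{Mo},
see also \cite{JV}. Over $\CC$, on the other hand, Buzzard and Lu \cite{BL}
showed that elliptic K3 surfaces are dominated by $\CC^2$. Their construction
uses the uniformization of the fibers by $\CC$, which has no non-archimedean
counterpart. Nevertheless, over $\CC_p$ the conjecture fails for every one of
these surfaces.

\begin{Theoremx}
Let $p$ be a prime. A projective K3 surface over $\CC_p$ with a genus one
fibration contains a Zariski dense entire curve.
\end{Theoremx}

We assume nothing about the prime, the reduction of the surface, its singular
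fibers, or the existence of a section.

The underlying principle goes back to Poincar\'e: a small disc that is expanded
by a self-map extends to an entire curve. On complex K3 surfaces, this yields
the unstable manifolds of automorphisms studied by Cantat \cite{Ca}. Horseshoes
for non-archimedean H\'enon maps appear in \cite{ADP}, and the dynamics of
automorphisms of degenerating K3 surfaces in \cite{Fi}. However, our surface
may have a finite automorphism group, and an automorphism of a smooth model
expands nothing. Instead, we take the expansion from the points of
indeterminacy of fiberwise multiplication, which blows up the node of a
singular fiber to the whole fiber. Multiplication along a second fibration, by
an integer $p$-adically close to $1$, moves this fiber slightly off its node.
The composition of the two maps sends a tiny disc in the fiber to a disc of
fixed size that lies close to the fiber, and we repeat this infinitely often.
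The $p$-adic interpolation of self-maps is in the spirit of Skolem's method,
compare \cite{ABR}. To obtain a second fibration we pass to twists, whose use,
like the study of torsion multisections, we borrow from Bogomolov and
Tschinkel \cite{BT}.

\begin{Corollaryx}
Over $\CC_p$, all K3 surfaces of Picard rank $\rho\geq5$, all Enriques
surfaces, and all Hilbert schemes of points on these surfaces contain Zariski
dense entire curves.
\end{Corollaryx}

Our method does not apply to K3 surfaces without a genus one fibration. These
have $\rho\leq4$, and we make no claim about them.

There are three sections.

Section \ref{sec: generalities} describes fiberwise multiplication near a nodal
fiber, and shows that such a fiber is not a torsion multisection of a second
fibration.

Section \ref{sec: charts} introduces \emph{charts} and the relation that one
chart \emph{feeds} another. A cycle for this relation produces a Zariski dense
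entire curve, and we give two sources of feeding charts.

Section \ref{sec: main} contains the proof of the theorem. We dominate the given
surface by a K3 surface with two suitable fibrations, and on the latter we find
a cycle of charts.

\section{Generalities}
\label{sec: generalities}

We work over $K:=\CC_p$, all K3 surfaces are projective, and analytic means
rigid analytic. For purely algebraic statements we fix a field isomorphism
$K\cong\CC$ and use topology and Hodge theory. Our reference for K3 surfaces is
\cite{Hu}.

\begin{Theorem}[Berkovich {\cite[Section 4.5]{Be}}]
\label{berkovich}
Every analytic map from $\Aff^1$ to a smooth projective curve of positive
genus is constant. \qed
\end{Theorem}

Hence, an entire curve in a K3 surface $Y$ is either Zariski dense or contained
in a rational curve. Since $Y$ is not uniruled, it contains only countably many
rational curves.

A dominant rational self-map $g$ of $Y$ is defined outside a finite set. It
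multiplies the $2$-form by a non-zero constant, and so it is \'etale wherever it
is defined. Consequently, if $\psi$ is a non-constant analytic map from a closed
disc to $Y$, then $g\circ\psi$ is defined outside a finite set and extends to a
non-constant analytic map on the whole disc.

Let $\pi:Y\to\PP^1$ be a genus one fibration with irreducible fibers. Its
singular fibers are nodal or cuspidal. We write $J\to\PP^1$ for the smooth group
scheme $\Pic^0_{Y/\PP^1}$, which is the smooth locus of the Jacobian K3 surface.
The smooth locus of $\pi$ is a $J$-torsor. A divisor $H$ of degree $d\geq2$ on
the fibers defines
$$
 \alpha:Y\dashrightarrow J,\qquad z\mapsto\OO(dz-H),
$$
which is an \'etale morphism on the smooth locus of $\pi$. For every integer
$m\equiv1\bmod d$, we obtain a dominant rational self-map
$$
 [m]:Y\dashrightarrow Y,\qquad z\mapsto z+\tfrac{m-1}{d}\,\alpha(z).
$$

\begin{Lemma}
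\label{tate}
Let $C$ be a nodal fiber of $\pi$. There exist a local parameter $q$ at
$\pi(C)$, a number $0<r<1$, and an analytic map
$$
 \tau:\Omega:=\{(x,y)\in\Aff^2\,:\,|xy|<r,\ |x^2y|<1,\ |xy^2|<1\}\to Y
$$
with $q\circ\pi\circ\tau=xy$ and the following properties.
\begin{enumerate}
\item The map $\tau$ is a local isomorphism at every point of the two axes. It
 sends the origin to the node of $C$, and each punctured axis isomorphically
 onto the smooth locus of $C$.
\item In the Tate uniformization $K^*/q^\ZZ$ of the fibers of $J$, the point
 $\alpha(\tau(x,y))$ is the class of $x^d$, provided that $xy\neq0$.
\item If $m\equiv1\bmod d$, $b\in\ZZ$, and $xy\neq0$, then
 $$
  [m]\,\tau(x,y)=\tau\bigl(x^m(xy)^{-b},\,x^{-m}(xy)^{b+1}\bigr)
 $$
 whenever both arguments lie in $\Omega$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Choose a smooth point of $C$ at which $\alpha$ vanishes. As $\alpha$ is \'etale,
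this point extends to a section over a small disc on which $\alpha$ vanishes.
The section identifies $Y$ over this disc with the Weierstrass model of $J$,
and it turns $\alpha$ and $[m]$ into multiplication by $d$ and by $m$.

The $j$-invariant has a simple pole at $\pi(C)$, and so the Tate parameter $q$
is a local parameter. Our Weierstrass model is a quadratic twist of the Tate
curve by a unit, which is a square on a smaller disc. Thus, we may identify the
two. By \cite[Theorem V.3.1]{Si}, the point $x\in K^*/q^\ZZ$ has Weierstrass
coordinates
$$
 \sum_{n\geq0}\Bigl(\frac{q^nx}{(1-q^nx)^2}+\frac{q^ny}{(1-q^ny)^2}\Bigr)-2s_1(q),
 \quad
 \sum_{n\geq0}\Bigl(\frac{(q^nx)^2}{(1-q^nx)^3}-\frac{q^ny}{(1-q^ny)^3}\Bigr)+s_1(q),
$$
where $y=q/x$ and $s_1(q)=\sum_{n\geq1}nq^n/(1-q^n)$. With $q=xy$, these series
define $\tau$ on $\Omega$, the poles along $x=1$ and $y=1$ going to the zero
section. This gives (2) and (3).

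The linear terms of the two series are $x+y$ and $-y$, and the Weierstrass
coordinates are local coordinates on $Y$ at the node. Hence $\tau$ is a local
isomorphism at the origin. On a punctured axis, $\tau$ is the usual
parametrization of the smooth locus of a nodal cubic, and $xy$ is a submersion
there. This gives (1).
\end{proof}

We call such a $\tau$ a \emph{Tate parametrization} at $C$, and the germ
$t\mapsto\tau(t,0)$ its \emph{branch}. If we compose the uniformization of $J$
with inversion, then $\tau(y,x)$ is a Tate parametrization, too. Thus, both
branches of $C$ at the node occur.

\begin{Definition}
Two genus one fibrations $\pi,\pi'$ on $Y$, with fiber classes $F,F'$, form an
\emph{admissible pair} if
\begin{enumerate}
\item all fibers of $\pi$ and $\pi'$ are irreducible,
\item $d:=F\cdot F'\geq8$, and
\item at least one of the two has a nodal fiber.
\end{enumerate}
We then define $J,\alpha,[m]$ for $\pi$ using $H=F'$, and $J',\alpha',[m]'$ for
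$\pi'$ using $H=F$.
\end{Definition}

This definition is symmetric, and so everything we prove about an admissible
pair also holds with $\pi$ and $\pi'$ interchanged.

\begin{Lemma}
\label{non-torsion}
Let $\pi,\pi'$ be an admissible pair and $C$ a nodal fiber of $\pi$. Then no
positive multiple of $\alpha'$ vanishes identically on $C$.
\end{Lemma}

\begin{proof}
Suppose that $n\alpha'$ does. Inside the smooth locus of $\pi'$, the zero scheme
of $n\alpha'$ is \'etale over $\PP^1$, and hence so is $C$. For a singular fiber
$F'_v$ of $\pi'$, let $e_v\geq0$ be its intersection multiplicity with $C$ at the
singular point of $F'_v$. Then $C$ meets $F'_v$ transversally in $d-e_v$ further
points.

If $F'_v$ is cuspidal, then $n\alpha'$ has only one zero on its smooth locus.
Moreover $e_v\leq6$, since $C$ has at most two branches at any point, and a
smooth branch meets a cusp with multiplicity at most $3$. This contradicts
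$d\geq8$. Therefore, $\pi'$ has $24$ singular fibers, all nodal.

At most $25$ branches of $C$ pass through their nodes. The Riemann--Hurwitz
formula for the normalization of $C$ gives $\sum_ve_v\leq2d-2+25$. So, for some
$v$ we have
$$
 e_v\leq(2d+23)/24\leq(d-1)/4.
$$
Let $E$ be a general fiber of $\pi'$, and let $S$ be the set of ordered pairs of
distinct points of $C\cap E$. The local monodromy at $v$ fixes at least $d-e_v$
of these points, and thus at least $9/16$ of the elements of $S$.

On the other hand, the vanishing cycles generate $H_1(E,\ZZ)$, because the
Jacobian K3 surface is simply connected. For every prime $\ell$, two of them are
independent modulo $\ell$, and their transvections generate
$\mathrm{SL}_2(\FF_\ell)$. The difference of a pair in $S$ is a non-zero torsion
point of $\Pic^0(E)$. Taking a suitable multiple of it, we map each monodromy
orbit in $S$ equivariantly onto $\FF_\ell^2\setminus\{0\}$ for some $\ell$. The
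fibers of this map have equal size, and a transvection fixes a proportion
$1/(\ell+1)\leq1/3$ of the target. Hence the local monodromy at $v$ fixes at most
$1/3$ of $S$, which is absurd.
\end{proof}

\section{Charts and feeding}
\label{sec: charts}

Here we reduce the construction of an entire curve to a local statement about
self-maps. Afterwards, we verify this statement near the nodes of an admissible
pair.

\begin{Definition}
A \emph{chart} on a K3 surface $Y$ is an analytic map $\theta:D\times D\to Y$,
where $D\subset\Aff^1$ is a closed disc around $0$, such that
$u\mapsto\theta(u,0)$ is non-constant with image in an integral curve
$C_\theta\subset Y$.
\end{Definition}

We do not ask that $\theta$ be an immersion.

\begin{Definition}
\label{feeds}
A chart $\theta'$ with disc $D'$ \emph{feeds} a chart $\theta$ with disc $D$ if
for every $\eta>0$ there exist a dominant rational self-map $g$ of $Y$, an affine
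map $a(u)=t+\delta u$ with $0<|\delta|\leq1/2$ and $a(D)\subseteq D'$, a closed
disc $D''\subseteq D'$ around $0$, and an analytic map
$G:a(D)\times D''\to D\times D$, such that
\begin{enumerate}
\item $\theta\circ G=g\circ\theta'$ wherever the right hand side is defined,
\item $\|G(a(u),0)-(u,0)\|\leq\eta$ for all $u\in D$, and
\item the image of $u\mapsto\theta(G(a(u),0))$ is not contained in $C_\theta$.
\end{enumerate}
\end{Definition}

\begin{Theorem}
\label{criterion}
Let $\theta^0,\theta^1,\ldots,\theta^s=\theta^0$, with $s\geq1$, be charts on a K3
surface $Y$ such that $\theta^n$ feeds $\theta^{n-1}$ for all $n$. Then $Y$
contains a Zariski dense entire curve.
\end{Theorem}

\begin{proof}
We extend the sequence of charts periodically and denote the disc of $\theta^n$
by $D_n$. The analytic maps $D_n\to D_n\times D_n$ form a complete metric space
for the supremum norm, which contains $\iota_n(u):=(u,0)$. Let $Z_1,Z_2,\ldots$ be
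a sequence of curves in which every rational curve of $Y$ occurs.

We will choose closed balls $U_n$ around $\iota_n$ for $n\geq0$, and data
$(g_n,a_n,G_n)$ as in Definition \ref{feeds} for $n\geq1$, such that
$$
 R_n(\varphi):=G_n\circ\varphi\circ a_n
$$
defines a continuous map $R_n:U_n\to U_{n-1}$, and such that
\begin{enumerate}
\item[(a)] $\theta^n\circ\varphi$ is non-constant for all $\varphi\in U_n$,
\item[(b)] $R_{k+1}\circ\cdots\circ R_n(U_n)$ has diameter at most $1/n$ for all
 $k<n$, and
\item[(c)] for all $\varphi\in U_n$, the image of $\theta^{n-1}\circ R_n(\varphi)$
 is not contained in the Zariski closure $Z_n'$ of
 $(g_1\circ\cdots\circ g_{n-1})^{-1}(Z_n)$.
\end{enumerate}
Any small ball will do for $U_0$. Suppose that the choices up to $n-1$ have been
made. An irreducible component of $Z_n'$ other than $C_{\theta^{n-1}}$ does not
contain the image of $\theta^{n-1}\circ\iota_{n-1}$, and this persists for maps
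close to $\iota_{n-1}$. Thus, if we choose $(g_n,a_n,G_n)$ for a sufficiently
small $\eta$, then conditions (2) and (3) show that $R_n(\iota_n)$ lies in
$U_{n-1}$ and that $\iota_n$ satisfies (c). By the ultrametric inequality, $R_n$
is defined on a ball around $\iota_n$, and it is continuous there. Since
$U_{n-1}$ is open and (a), (c) are open conditions, every sufficiently small ball
$U_n$ has the required properties.

By (b), the limits
$$
 \varphi_k:=\lim_{n\to\infty}R_{k+1}\circ\cdots\circ R_n(\iota_n)\in U_k
$$
exist, and $\varphi_{k-1}=R_k(\varphi_k)$. The maps
$\psi_k:=\theta^k\circ\varphi_k$ are non-constant and satisfy
$\psi_{k-1}=g_k\circ\psi_k\circ a_k$ on $D_{k-1}$. Therefore,
$$
 g_1\circ\cdots\circ g_k\circ\psi_k\circ a_k\circ\cdots\circ a_1
$$
is a non-constant analytic map on the disc $(a_k\circ\cdots\circ a_1)^{-1}(D_k)$,
and it extends the corresponding map for $k-1$. These discs are increasing and
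their radii tend to infinity. So, the maps glue to an entire curve.

If this curve were not Zariski dense, it would lie in some $Z_n$ by Theorem
\ref{berkovich}. Then $\psi_{n-1}=\theta^{n-1}\circ R_n(\varphi_n)$ would have
image in $Z_n'$, contrary to (c).
\end{proof}

For the rest of this section, let $\pi,\pi'$ be an admissible pair on $Y$. Let $C$
be a nodal fiber of $\pi$ with node $P$, let $\tau$ be a Tate parametrization at
$C$, and let $C'$ be the fiber of $\pi'$ through $P$. For $k\geq0$ we put
$$
 \theta_k(x,h):=\tau(x,x^kh).
$$
Restricted to a small bidisc, this is a chart with curve $C$. For $b\in d\ZZ$ and
$m=1+b(k+1)$, Lemma \ref{tate} gives
\begin{equation}
\label{monomial}
 [m]\,\theta_k(x,h)=\theta_k(xh^{-b},h^m),
\end{equation}
provided that $xh\neq0$ and both sides are defined.

Let $Y_0:=Y$ and $P_0:=P$. Inductively, let $Y_{k+1}$ be the blow-up of $Y_k$ in
$P_k$, and let $P_{k+1}$ be the point over $P_k$ on the strict transform of the
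branch of $\tau$. Then $x$ and $h=y/x^k$ are coordinates at $P_k$, in which
$\theta_k$ is the projection $Y_k\to Y$. As $C\neq C'$, there is a smallest $k_0$
such that $P_{k_0}$ is a smooth point of the reduced fiber of
$\pi':Y_{k_0}\to\PP^1$.

\begin{Lemma}
\label{neron}
For some $N\geq1$, the rational map $N\alpha':Y_{k_0}\dashrightarrow J'$ is
regular at $P_{k_0}$.
\end{Lemma}

\begin{proof}
If $k_0=0$, then $\pi'$ is smooth at $P$ and we take $N=1$. Otherwise, the
reduced fiber near $P_{k_0}$ is the last exceptional curve. The branch is
transversal to this curve, whose multiplicity $e$ in the fiber is therefore the
intersection multiplicity of the branch with $C'$. So, an \'etale neighborhood of
$P_{k_0}$ is smooth over a curve $B$ that is ramified of order $e$ over $\pi'(P)$.

The Weierstrass model of $J'$ remains minimal on $B$. This is clear if $C'$ is
nodal. If $C'$ is cuspidal, then $e\leq3$, and the discriminant vanishes to order
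$2e<12$. Hence $J'\times_{\PP^1}B$ is the identity component of the N\'eron
model. By the N\'eron mapping property, $\alpha'$ extends to a morphism from our
neighborhood to the N\'eron model, and we let $N$ be the order of the component
group.
\end{proof}

We call a point $z$ of a commutative algebraic group over $K$ \emph{bounded} if
$n!\cdot z\to0$. This property does not change if we replace $z$ by a positive
multiple. Every point of the additive group is bounded. As the residue field of
$K$ is $\overline{\FF}_p$, a point $c\in K^*$ is bounded if and only if $|c|=1$.
Finally, every point of an elliptic curve is bounded. Indeed, in the case of good
reduction some multiple lies in the formal group, and on a Tate curve some
multiple is represented by a unit, because $|K^*|=p^\QQ$.

\begin{Definition}
The Tate parametrization $\tau$ is \emph{bounded} if the point
$(N\alpha')(P_{k_0})$ of Lemma \ref{neron} is bounded in its fiber of $J'$.
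\end{Definition}

In particular, $\tau$ is bounded unless $C'$ is nodal.

\begin{Proposition}
\label{bounded}
If $\tau$ is bounded, then $\theta_k$ feeds itself for some $k$.
\end{Proposition}

\begin{proof}
We first interpolate the maps $[m]'$. Let $\partial$ be the Hamiltonian vector
field on $Y$ of a local parameter at $\pi'(P)$. Near $C'$, it is regular, tangent
to the fibers of $\pi'$, and non-zero on the smooth locus of $\pi'$. Thus, it
corresponds to a generator of the Lie algebra of $J'$. A vector field tangent to a
reduced curve vanishes at its singular points, and a vector field lifts to the
blow-up of a zero. Hence $\partial$ lifts to $Y_{k_0}$.

Since $\tau$ is bounded, we may increase $N$ so that, near $P_{k_0}$, the map
$N\alpha'$ takes values in a neighborhood of the zero section that is parametrized
by the exponential map of $J'$. So $N\alpha'=\exp(\lambda\partial)$ for an analytic
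function $\lambda$ near $P_{k_0}$. Let $\Psi_\varepsilon(z)$ be the image of $z$
under the flow of $\partial$ at time $\varepsilon\lambda(z)$. This is analytic in
$(\varepsilon,z)$ near $(0,P_{k_0})$, it preserves $\pi'$, and $\Psi_0$ is the
identity. On a smooth fiber, the flow at a small time $s$ is translation by
$\exp(s\partial)$. Consequently,
\begin{equation}
\label{interpolation}
 \Psi_\varepsilon\ \text{ lifts }\ [1+\varepsilon Nd]'
 \quad\text{for all $\varepsilon\in\ZZ$ with $|\varepsilon|$ small.}
\end{equation}

Next, we determine $k$. Suppose that the family $\Psi_\varepsilon$ lifts to an
analytic family near $(0,P_k)$ for some $k\geq k_0$. In the coordinates $(x,h)$ at
$P_k$ we write
$$
 \Psi_\varepsilon(t,0)=(x(\varepsilon,t),h(\varepsilon,t)),\qquad
 x(0,t)=t,\quad h(0,t)=0.
$$
Let $t_0(\varepsilon)$ be the analytic solution of $x(\varepsilon,t)=0$ with
$t_0(0)=0$, and put $c(\varepsilon):=h(\varepsilon,t_0(\varepsilon))$. Assume that
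$c$ vanishes identically. Then $\Psi_\varepsilon(t_0(\varepsilon),0)=P_k$. Since
$\Psi_\varepsilon$ preserves $\pi'$, which is non-constant on the branch, $t_0$
vanishes identically. So all $\Psi_\varepsilon$ fix $P_k$, and the family lifts
to $Y_{k+1}$.

This cannot go on forever. Otherwise, the $y$-coordinate of the image of the
branch under $\Psi_\varepsilon$ would be a power series in $(\varepsilon,t)$
divisible by every power of $x(\varepsilon,t)$, hence zero. Then
$\Psi_\varepsilon$ would map the branch to itself. As it preserves $\pi'$ and
$\Psi_0$ is the identity, it would fix the branch pointwise. Thus, $\lambda$ would
vanish on the branch and $N\alpha'$ on $C$, contradicting Lemma
\ref{non-torsion}. We may therefore fix $k$ such that $c$ is not identically
zero.

Now, let $\varepsilon=p^j$ with $j\to\infty$. Then $c=c(\varepsilon)$ is non-zero
for large $j$, and it tends to zero. We put
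$$
 m:=1+d(k+1),\qquad\delta:=c^d,\qquad a(u):=t_0(\varepsilon)+\delta u .
$$
Uniformly for $u$ in the disc $D$ of the chart, we have
$$
 x(\varepsilon,a(u))=\delta u\,(1+o(1)),\qquad
 h(\varepsilon,a(u))=c+O(\delta)=c\,(1+o(1)).
$$
Let $G$ be $\Psi_\varepsilon$ followed by $(x,h)\mapsto(xh^{-d},h^m)$. Then
$$
 G(a(u),0)=\bigl(u\,(1+o(1)),\ c^m(1+o(1))\bigr)\longrightarrow(u,0).
$$
For large $j$ and a small disc $D''$ depending on $j$, the map $G$ is analytic on
$a(D)\times D''$ with values in $D\times D$. By \eqref{monomial} and
\eqref{interpolation}, we have $\theta_k\circ G=g\circ\theta_k$ with
$g:=[m]\circ[1+\varepsilon Nd]'$. Finally, the preimage of $C$ under $\theta_k$ is
given by $xh=0$, and both coordinates of $G(a(u),0)$ are non-zero for $u\neq0$.
This verifies the three conditions of Definition \ref{feeds}.
\end{proof}

In the unbounded case, multiplication along $\pi'$ is already expanding.

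\begin{Proposition}
\label{unbounded}
Assume that $\tau$ is not bounded. Let $\tau'$ be a Tate parametrization at the
nodal fiber $C'$, with charts $\theta'_k$. Suppose that, for some $k\geq0$,
$$
 \theta_k(x,h)=\theta'_k\bigl(x'(x,h),h'(x,h)\bigr)
$$
near the origin, where $x',h'$ are analytic, $x'(t,0)$ has a simple zero at $t=0$,
and $c:=h'(0,0)\neq0$. Then $\theta_k$ feeds $\theta'_k$.
\end{Proposition}

\begin{proof}
Along the branch of $\tau$, the Tate parameter of $\pi'$ is $(x')^{k+1}h'$. By
Lemma \ref{tate}, the point $(k+1)\alpha'$ is the class of $(x')^{d(k+1)}$, which
is that of $(h')^{-d}$. At $t=0$ it specializes to $c^{-d}\in K^*$. Since $\tau$ is
not bounded, we conclude that $|c|\neq1$.

Let $b\in d\ZZ$ tend to $+\infty$ or $-\infty$ in such a way that $c^b\to0$. Let
$\mu$ be the derivative of $x'(t,0)$ at $t=0$, and put
$$
 m:=1+b(k+1),\qquad a(u):=c^b\mu^{-1}u,\qquad
 G:=\bigl(x'(h')^{-b},(h')^m\bigr).
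$$
For bounded $u$, we have $x'=c^bu\,(1+O(c^b))$ and $h'=c\,(1+O(c^b))$ at the point
$(a(u),0)$. By the ultrametric inequality, every integral power of $1+O(c^b)$ is
again $1+O(c^b)$, with the same constant. As $c^m\to0$, we find
$$
 G(a(u),0)=\bigl(u\,(1+o(1)),\ c^m(1+o(1))\bigr)\longrightarrow(u,0).
$$
Formula \eqref{monomial} for $\pi'$ gives $\theta'_k\circ G=[m]'\circ\theta_k$, and
we finish as in the previous proof.
\end{proof}

\section{Zariski Dense Entire Curves}
\label{sec: main}

It remains to produce an admissible pair and to arrange its charts in a cycle.
The first task is algebraic, and we carry it out over $\CC$.

Let $X$ be a K3 surface, $\Lambda=H^2(X,\ZZ)$, and $\omega\in\Lambda_\CC$ its
period. Up to sign and reflections in $(-2)$-classes, every primitive isotropic
$f\in\Pic(X)$ is the fiber class of a genus one fibration. If no $(-2)$-class of
$\Pic(X)$ is orthogonal to $f$, then all its fibers are irreducible. We set
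$$
 \Lambda_f:=f^\perp/\ZZ f\quad\supseteq\quad W_f:=(f^\perp\cap\Pic(X))/\ZZ f .
$$
The first lattice is unimodular and carries a Hodge structure, and the second is
its negative definite sublattice of Hodge classes. After choosing an isotropic
$f^*\in\Lambda$ with $f\cdot f^*=1$, we can write
$\Lambda=\langle f,f^*\rangle\oplus\Lambda_f$ and $\omega=\omega_0+zf$ with
$\omega_0\in\Lambda_f\otimes\CC$ and $z\in\CC$.

Suppose that $f$ is a fiber class. For $m\neq0$, let $X^{(m)}$ be the K3 surface
that compactifies the family of invertible sheaves of degree $m$ on the smooth
fibers. It is dominated by $X$ via $x\mapsto\OO(mx)$. It is a moduli space of
sheaves with Mukai vector $v=(0,f,m)$, and so $H^2(X^{(m)},\ZZ)$ is Hodge isometric
to $v^\perp/\ZZ v$, with $\pm(0,0,1)$ corresponding to the fiber class, see
\cite{Mu} and \cite[Chapters 10, 11, and 16]{Hu}. This quotient is the sum of
$\Lambda_f$ and the hyperbolic plane with basis $(0,0,-1)$, $(1,mf^*,0)$, and in it
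$(0,f,0)=m\,(0,0,-1)$. Thus,
\begin{equation}
\label{period}
 X^{(m)}\ \text{ has period }\ \omega_0+mzf.
\end{equation}
For $\nu\in\Lambda_f$ there is an isometry of $\Lambda$ that fixes $f$ and sends
$x\in\Lambda_f$ to $x+(\nu\cdot x)f$. Hence the coefficient of $f$ matters only
modulo $\Lambda_f\cdot\omega_0$. If $f\cdot\Pic(X)=n\ZZ$, then pairing $\omega$ with
a divisor of fiber degree $n$ shows that $nz\in\Lambda_f\cdot\omega_0$.

\begin{Lemma}
\label{cuspidal}
If all singular fibers of the fibration defined by $f$ are cuspidal, then
$\Lambda_f$ has a Hodge isometry $\zeta$ with $1+\zeta+\zeta^2=0$.
\end{Lemma}

\begin{proof}
By \eqref{period}, we may replace $X$ by its Jacobian $X^{(n)}$. The $j$-invariant
has no poles and vanishes at the singular fibers, and so the equation is
$y^2=x^3+a(s)$. The quotient by the automorphism of order $3$ that rescales $x$ is
a $\PP^1$-bundle over $\PP^1$. Therefore, the invariant cohomology is spanned by
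the fiber and the zero section.
\end{proof}

\begin{Lemma}
\label{twist}
Let $f$ be a fiber class on $X$, let $T$ be the transcendental lattice, $\ell$ a
prime not dividing $\disc\Pic(X)$, and $t\in T\setminus\ell T$. Then $X$ is
dominated by a K3 surface $Y$ whose Picard lattice is isometric to
$$
 M:=\{A\in\Pic(X)\,:\,\ell\mid A\cdot f\},\qquad
 (A,A')_M:=A\cdot A'+\frac{(A\cdot f)(A'\cdot f)}{\ell^2}\,t^2 .
$$
\end{Lemma}

\begin{proof}
By surjectivity of the period map, there is a complex K3 surface $Y$ with period
$\omega+\ell^{-1}(t\cdot\omega)f$. A class $E\in\Lambda$ lies in $\Pic(Y)$ if and
only if $A:=E+\ell^{-1}(E\cdot f)\,t$ lies in $\Pic(X)_\QQ$. Since $T$ is unimodular
at $\ell$, pairing with $T$ shows that in this case $\ell$ divides
$E\cdot f=A\cdot f$, and then $A$ is integral. So $E\mapsto A$ is an isometry from
$\Pic(Y)$ onto $M$. In particular, $Y$ is projective.

After changing the marking, $f$ is a fiber class on $Y$. The integer $n$ above
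divides $\disc\Pic(X)$, and so there is an $m>0$ with $m\equiv1\bmod n$ and
$m\equiv0\bmod\ell$. Since $t\cdot\omega\in\Lambda_f\cdot\omega_0$, we get
$$
 m\,(z+\ell^{-1}t\cdot\omega)\equiv z\mod\Lambda_f\cdot\omega_0 .
$$
By \eqref{period} and the Torelli theorem, $Y^{(m)}\cong X$.
\end{proof}

\begin{Proposition}
\label{admissible}
A K3 surface $X$ with a genus one fibration is dominated by a K3 surface with an
admissible pair.
\end{Proposition}

\begin{proof}
Let $f$ be the fiber class. We choose an isotropic $e_0\in\Pic(X)$ with
$k:=e_0\cdot f>0$, for example $2(H\cdot f)H-H^2f$ with $H$ ample. Below, we will
specify a class $w\in\Pic(X)$ orthogonal to $f$ and $e_0$, a prime $\ell\geq11$ not
dividing $k\cdot\disc\Pic(X)\cdot\disc W_f$, and a class $t\in T\setminus\ell T$
with $t^2\equiv-w^2\bmod\ell$. Let $Y$ and $M=\Pic(Y)$ be as in Lemma \ref{twist}.
Then
$$
 e:=\ell e_0+kw-\frac{k(w^2+t^2)}{2\ell}\,f
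$$
is an isotropic vector of $M$ with $(e,f)_M=k\ell$. The lattice
$L:=f^\perp\cap\Pic(X)$ is also the orthogonal complement of $f$ in $M$, with the
same form, and
\begin{equation}
\label{splitting}
 M\otimes\ZZ_\ell=\ZZ_\ell\,e\oplus(L\otimes\ZZ_\ell),\qquad
 (A,e)_M=\ell\,A\cdot e_0+k\,A\cdot w\quad\text{for }A\in L.
\end{equation}
We write $\Lambda_e$ and $W_e$ for the lattices attached to the primitive vector on
the ray of $e$, which differs from $e$ by a factor prime to $\ell$.

(1) Assume that $\rho(X)\geq3$. Only finitely many $x\in W_f$ satisfy $x^2=-2k^2$.
We choose $w\neq0$ with $w\cdot x\neq0$ for all of them, and then $\ell$ dividing
neither $w^2$ nor any of these products. A suitable $t$ exists, since a
non-degenerate quadratic form of rank at least $2$ over $\FF_\ell$ represents every
non-zero element.

Suppose that $r\in M$ is a $(-2)$-class orthogonal to $e$, and write
$r\cdot f=j\ell$. Then $A:=kr-je$ lies in $L$, has square $-2k^2$, and is
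orthogonal to $e$. By \eqref{splitting}, $\ell$ divides $A\cdot w$, contrary to our
choice. So, the fibration defined by $e$ has irreducible fibers.

Again by \eqref{splitting}, we have
$$
 W_e\otimes\ZZ_\ell\cong\{x\in W_f\otimes\ZZ_\ell\,:\,\ell\mid x\cdot w\}
 =w^\perp\oplus\ZZ_\ell\,\ell w .
$$
The discriminant group of this lattice is cyclic of order $\ell^2$, and every
isometry acts on it as $\pm1$. Thus, no isometry satisfies $1+\zeta+\zeta^2=0$. By
Lemma \ref{cuspidal}, the fibration defined by $e$ has a nodal fiber.

Now, we replace $X$ by $Y$ with this new fibration and carry out the construction
once more. This time, $L$ contains no $(-2)$-class. Hence both $f$ and $e$ define
fibrations with irreducible fibers, and the second one has a nodal fiber. They are
distinct, because $\ell$ divides $\disc W_e$ but not $\disc W_f$. The intersection
number of their fibers is a positive multiple of $\ell$, as
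$(f,M)_M\subseteq\ell\ZZ$. So, they form an admissible pair.

(2) Assume that $\rho(X)=2$. We take $w=0$ and $\ell\equiv2\bmod3$. A suitable $t$
exists, since $T$ has rank $20$. Here,
$M\otimes\ZZ_\ell=\ZZ_\ell\,e\oplus\ZZ_\ell f$, and the form on $M$ is divisible by
$\ell$. Thus, $Y$ has no $(-2)$-classes, and $e$, $f$ define two fibrations with
irreducible fibers whose intersection number is at least $\ell$. Suppose that
neither of them has a nodal fiber.

Orthogonal projection identifies the lattices $\Lambda_e$ and $\Lambda_f$ of $Y$
with unimodular overlattices of the transcendental lattice $T_Y$. Comparing
discriminants, the $\ell$-part of $\Lambda_f/T_Y$ has order $\ell$. If
$x\in\Lambda_e\cap\Lambda_f$, then $x+\beta e$ and $x+\gamma f$ are integral classes
for some $\beta,\gamma\in\QQ$. Their difference lies in $M$, and so $\beta$ and
$\gamma$ are $\ell$-integral. This shows that
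$(\Lambda_e\cap\Lambda_f)\otimes\ZZ_\ell=T_Y\otimes\ZZ_\ell$.

The Hodge endomorphisms of $T_Y\otimes\QQ$ form a field \cite[Chapter 3]{Hu}.
Hence the two isometries provided by Lemma \ref{cuspidal} generate the same ring
$\ZZ[\zeta]$, and this ring acts on the $\ell$-part of
$\Lambda_f/(\Lambda_e\cap\Lambda_f)$, which has order $\ell$. This is impossible for
$\ell\equiv2\bmod3$.
\end{proof}

We can now prove the theorem stated in the introduction.

\begin{Theorem}
\label{main}
A projective K3 surface $X$ over $\CC_p$ with a genus one fibration contains a
Zariski dense entire curve.
\end{Theorem}

\begin{proof}
The composition of a Zariski dense entire curve with a dominant rational map to a
projective variety extends to a Zariski dense entire curve. By Proposition
\ref{admissible}, it therefore suffices to treat a K3 surface $Y$ with an
admissible pair.

Let $\mathcal{N}$ be the finite and non-empty set of nodal fibers of the two
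fibrations. For $C\in\mathcal{N}$, let $C'$ be the fiber of the other fibration
through the node of $C$. If some Tate parametrization at some $C\in\mathcal{N}$ is
bounded, then Proposition \ref{bounded} and Theorem \ref{criterion} apply. So, we
assume that none is bounded. In particular, $C'\in\mathcal{N}$ for all
$C\in\mathcal{N}$.

First, suppose that the node of some $C$ is also the node of $C'$. Among the four
pairs consisting of a branch of $C$ and a branch of $C'$, we choose one with
maximal intersection multiplicity $k$. Let $\tau,\tau'$ be Tate parametrizations
with these branches, and write $\tau(x,y)=\tau'(x',y')$ near the origin. Then
$y'(x,0)$ vanishes to order $k$. Moreover, $x'(x,0)$ has a simple zero: for $k=1$
this follows from maximality, and for $k\geq2$ from the fact that $(x',y')$ are
coordinates. After substituting $y=x^kh$, both $x'/x$ and $y'/x^k$ are units near
$(x,h)=(0,0)$, and hence so is $h':=y'/(x')^k$. By Proposition \ref{unbounded},
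$\theta_k$ feeds $\theta'_k$. By symmetry, $\theta'_k$ feeds $\theta_k$, and Theorem
\ref{criterion} applies.

It remains to treat the case where the node of every $C\in\mathcal{N}$ is a smooth
point of $C'$. At least one branch of $C$ is transversal to $C'$, and we fix a Tate
parametrization $\tau_C$ with such a branch. The node of $C$ equals
$\tau_{C'}(0,c)$ for some $c\neq0$, and $\tau_{C'}$ is a local isomorphism at this
point. Thus, $\tau_C=\tau_{C'}(x',h')$ near the origin, with $h'(0,0)=c$. By
transversality, $x'(t,0)$ has a simple zero. Proposition \ref{unbounded} with $k=0$
shows that the chart $\tau_C$ feeds the chart $\tau_{C'}$. The self-map
$C\mapsto C'$ of $\mathcal{N}$ has a periodic orbit, which gives a cycle of charts,
and we apply Theorem \ref{criterion} once more.
\end{proof}

\begin{Corollary}
Let $X$ be a K3 surface of Picard rank at least $5$ or an Enriques surface over
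$\CC_p$. Then, for all $n\geq1$, both $X^n$ and the Hilbert scheme $X^{[n]}$ contain
Zariski dense entire curves.
\end{Corollary}

\begin{proof}
An indefinite lattice of rank at least $5$ is isotropic, and the K3 cover of an
Enriques surface has Picard rank at least $10$. So, Theorem \ref{main} provides a
Zariski dense entire curve $\psi$ in $X$.

Since $\psi(K)^n$ is Zariski dense in $X^n$, so is some countable subset
$\{(\psi(v_{1j}),\ldots,\psi(v_{nj}))\}_{j\geq1}$. There are entire functions $g_i$
with $g_i(p^{-j})=v_{ij}$ for all $j$. For instance, take a series
$$
 \sum_{j\geq1}c_j\,(p^ju)^{n_j}\prod_{l<j}(u-p^{-l}),
$$
where we successively choose $c_j$ to obtain the value at $p^{-j}$, and then $n_j$ so
large that the $j$-th term has norm at most $1/j$ on $|u|\leq p^{j-1}$. Then
$(\psi\circ g_1,\ldots,\psi\circ g_n)$ is Zariski dense in $X^n$, which dominates
$X^{[n]}$.
\end{proof}

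\begin{Remark}
We close by indicating where the hypotheses enter.
\begin{enumerate}
\item We used that the residue field of $\CC_p$ is $\overline{\FF}_p$ and that its
 value group has rational rank one in order to determine the bounded points. In
 residue characteristic zero, a non-torsion point is never bounded, and our
 argument breaks down.
\item The genus one fibration is needed to produce rational self-maps. Every K3
 surface is covered by a family of genus one curves, but multiplication along such
 a family is in general only a correspondence, and correspondences do not preserve
 entire curves.
\end{enumerate}
\end{Remark}

\end{document}
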